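\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\slg}{\mathfrak{sl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\mc}{\mathcal}
\newcommand{\DD}{\mathscr D}
\newcommand{\KM}{\mathsf V}
\newcommand{\vl}{\vec\lambda}
\newcommand{\F}{\mathrm F}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
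\theoremstyle{remark}
\newtheorem{example}[equation]{\bf Example}

\begin{document}
\title{The Hodge filtration of KZ motives and the theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For rational $\kappa$ the KZ connection underlies a variation of mixed
Hodge structure, so spaces of tensor invariants carry a Hodge filtration
depending on the marked points. We determine this filtration whenever the
representations are of level $\kappa-h^\vee$.

For $\slg_r$ we show that it is cut out by the Hodge ideals of the theta
divisor on the moduli stack of bundles on $\PP^1$, and we prove a vanishing
theorem for these ideals. For an arbitrary simple Lie algebra we describe
it using the Kashiwara--Malgrange filtration along the same divisor. This
proves, in all types, the conjecture of Belkale, Fakhruddin and
Mukhopadhyay bounding the Hodge filtration by conformal blocks of higher
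level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complex simple Lie algebra $\g$ and dominant weights
$\vl=(\lambda_1,\dots,\lambda_n)$, $n\ge2$, and $\nu$. Put
\[
 V(\vl)=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n},\qquad
 E=E(\vl,\nu)=\Hom_\g(V(\vl),V_\nu).
\]
Let $\mc C_n$ be the space of $n$ distinct points of $\C$. The
Knizhnik--Zamolodchikov (KZ) equations for an $E$-valued function on
$\mc C_n$ are
\begin{equation}\label{e:KZ}
 \kappa\,\frac{\partial\phi}{\partial z_i}
 =\sum_{j\ne i}\frac{\phi\circ\Omega_{ij}}{z_i-z_j}.
\end{equation}
For rational $\kappa$ their solutions can be realised in the cohomology of
cyclic covers of hyperplane complements \cite{SV,L,BBM}. This gives a
variation of mixed Hodge structure $KZ_\kappa(\vl,\nu^*)$, the Hodge
realisation of the KZ motive of \cite{BFM}. Thus every $z\in\mc C_n$
determines a filtration
\[
 E=\F^0_\kappa\supset\F^1_\kappa\supset\dots\supset\F^D_\kappa\supset0,
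\]
where $D$ is the number of simple roots, with multiplicity, in
$\sum\lambda_i-\nu$.

Most of what is known about this filtration is numerical. For $\slg_r$ its
ranks are computed by an algorithm of Belkale, Fakhruddin and Mukhopadhyay
\cite{BFM}. Belkale and Fakhruddin \cite{BF2} found closed Pieri formulas
for these ranks and used them to test their conjectures on the weight
filtration. As for the subspaces themselves, Ramadas \cite{R} and Belkale
\cite{B} showed that conformal blocks lie in $\F^D_\kappa$, and it is
conjectured in \cite{BFM} that all the steps are bounded by conformal
blocks of higher level. The aim of this article is to determine the
subspaces.

\subsection{The theta divisor}

Let $G$ be the simply connected group of $\g$, and let $\Bun$ be the
moduli stack of $G$-bundles on $\PP^1$. The nontrivial bundles form a
reduced divisor $\Theta$, with complement $BG$. Let $\mc V$ be the tensor
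product of the evaluation bundles on $\Bun$ attached to $V_{\lambda_i}^*$
at $z_i$ and to $V_\nu$ at $\infty$. Then
\[
 E=H^0(\Bun,\mc V(*\Theta)),\qquad CB_j=H^0(\Bun,\mc V(j\Theta)),
\]
where $CB_j\subset E$ is the space of conformal blocks of level $j$, for
any integer $j$ such that all the weights are of level $j$ \cite{LS,T1}.
So the filtration by level is the filtration by order of pole along
$\Theta$.

Now let $\kappa=\ell+h^\vee$, with $\ell\ge0$ rational, and let $f$ be an
equation of $\Theta$ on a smooth chart. The $\DD$-module
$\mc O(*\Theta)f^\ell$ carries Saito's Hodge filtration. Let
$\mc F_k\subset\mc O(*\Theta)$ be the sheaf of those $g$ for which
$gf^\ell$ lies in its $k$-th step. In terms of the Hodge ideals $I_k$ of
Musta\c t\u a and Popa \cite{MP},
\begin{equation}\label{e:F}
 \mc F_k=I_k((m-\ell)\Theta)\otimes\mc O((m+k)\Theta),\qquad
 m=\lfloor\ell\rfloor+1 .
\end{equation}
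These sheaves do not depend on the weights or on the marked points.

\subsection{Results}

In all the statements below \emph{the $\lambda_i$ and $\nu$ are of level
$\ell$}, the point $z\in\mc C_n$ is arbitrary, and $k\ge0$.

\begin{theorem}\label{t:A}
Let $\g=\slg_r$. Then, as subspaces of $E$,
\[
 \F^{D-k}_\kappa=H^0(\Bun,\mc V\otimes\mc F_k).
\]
Moreover, $H^i(\Bun,\mc V\otimes\mc F_k)=0$ for all $i>0$.
\end{theorem}

For general $\g$ we let the level be a variable $s$. Let
$\mc G_k\subset\mc O(*\Theta)[s]$ be the sheaf of polynomials $g(s)$ of
degree at most $k$ such that, locally,
\[
 b(s)\,g(s)f^s\in\DD[s]f^s
\]
for some $b\in\C[s]$ with no root in the interval $(\ell,\infty)$. Setting
$s=\ell$ maps $\mc G_k$ onto $\mc F_k$, see Lemma \ref{l:V}.

\begin{theorem}\label{t:all}
Let $\g$ be any simple Lie algebra. Then $\F^{D-k}_\kappa$ is the image of
the map
\[
 H^0(\Bun,\mc V\otimes\mc G_k)\longrightarrow
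 H^0(\Bun,\mc V\otimes\mc F_k)\subset E
\]
given by setting $s=\ell$.
\end{theorem}

For $\g\ne\slg_r$ we do not prove that this map is onto. By \eqref{e:F},
the theorem nevertheless implies the assertion about the Hodge filtration
conjectured in \cite[Section 1.6.1]{BFM}:

\begin{corollary}\label{c:BFM}
If $\ell$ is an integer, then $\F^{D-k}_\kappa\subset CB_{\ell+k+1}$ for
every simple $\g$.
\end{corollary}

It also relates KZ motives built from unrelated cyclic covers.

\begin{corollary}\label{c:prod}
Let $\sigma\in E(\vec\mu,\xi)$ be a conformal block of level $j$ at $z$.
The Cartan product with $\sigma$ maps $\F^{D-k}_\kappa\subset E(\vl,\nu)$
into $\F^{D'-k}_{\kappa+j}\subset E(\vl+\vec\mu,\nu+\xi)$, where $D'$ is
the value of $D$ for the latter space.
\end{corollary}

\begin{example}
Take $\g=\slg_2$, $\kappa=3$, twelve copies of the fundamental weight, and
$\nu=0$, so $D=6$. The Pieri formula of \cite{BFM,BF2} gives
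$\dim\F^5_3=88$, whereas $\dim CB_3=89$. Theorem \ref{t:A} identifies the
hyperplane. Transversally to the locus of $\mc O(2)\oplus\mc O(-2)$, the
divisor $\Theta$ is a quadric cone in $\C^3$, so $I_1(\Theta)$ vanishes
there. Vanishing at this bundle is one nontrivial linear condition on
$CB_3$, and it defines $\F^5_3$.
\end{example}

\subsection{Methods}

The two Hodge filtrations in Theorem \ref{t:A} come from local systems
whose monodromies are powers of $e^{2\pi i/\kappa}$ and of
$e^{2\pi i\kappa}$ respectively, and we know of no correspondence between
them. We compare them by varying the level. On each side, the Hodge
filtration consists of the values at $s=\ell$ of polynomials of bounded
degree which lie in a certain lattice at every point $s>\ell$. On $\Bun$
this is a formula of Musta\c t\u a and Popa \cite{MP}, building on work of
Saito. On the KZ side it is Proposition \ref{p:poly}, which may be compared
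with the description of the $V$-filtration by poles of zeta functions in
\cite{DLY}.

We then show that the two systems of lattices agree, by identifying both
with the same lattices in Drinfeld's tensor category. On the KZ side we use
the classification of its autoequivalences by Neshveyev and Tuset
\cite{NT2}. On $\Bun$ we use the localisation theorem of Kashiwara and
Tanisaki \cite{KT} and the sewing construction of \cite{TUY}.

For the vanishing theorem we embed $\Bun$, piece by piece, in stacks of
matrix pencils, and apply the quantisation theorem \cite{T2,HL} together
with a theorem of Chen and Dirks \cite{CD}. Unstable strata were used in a
similar way for unfiltered $\DD$-modules by McGerty and Nevins \cite{MN}.
The closest earlier vanishing theorems are those of Teleman \cite{T1} for
$\mc V(j\Theta)$, and of Davis and Vilonen \cite{DV} for Hodge modules on
finite-dimensional flag varieties. The idea that global sections of a
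twisted Hodge module should form a Hodge structure is due to Schmid and
Vilonen \cite{ScV}.

\subsection{Organisation of the article}

Section \ref{s:level} expresses the Hodge filtration through the poles of
a Hermitian form. In Section \ref{s:form} this form is identified in
Drinfeld's category. Section \ref{s:theta} treats the theta divisor and
proves Theorem \ref{t:all} and Corollary \ref{c:prod}. Theorem \ref{t:A}
is proved in Section \ref{s:van}.

\subsection{Notation}

The invariant form satisfies $(\theta,\theta)=2$ for the highest root
$\theta$. We write $\Omega$ for the Casimir tensor, $h^\vee$ for the dual
Coxeter number, $v_\lambda\in V_\lambda$ for a highest weight vector, and
$c(\lambda)=(\lambda,\lambda+2\rho)$. A dominant weight is \emph{of level
$\ell$} if $(\lambda,\theta)\le\ell$. The variables $s$ and $\hbar$ are
always related by
\[
 \hbar=1/(s+h^\vee).
\]
Given a rational number $\ell_0\ge0$, we write $A$ for the ring of germs
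of holomorphic functions at $s=\ell_0$, and $K$ for its fraction field.
Conjugation on $K$ is $\bar a(s)=\overline{a(\bar s)}$.

\section{The Hodge filtration and variation of the level}\label{s:level}

In this section the dominant weights are arbitrary, $E\ne0$, and $z$ is
fixed. The main result is Proposition \ref{p:poly}.

\subsection{Recall of the KZ variations}

Write $\sum\lambda_i-\nu=\sum_{b=1}^D\beta_b$ with the $\beta_b$ simple
roots, and let $y_b$ be the Chevalley generator of weight $-\beta_b$. Let
$\Sigma\subset S_D$ be the stabiliser of $(\beta_b)$ and $\chi$ its sign
character. Put
\[
 R=\prod_{i<j}(z_i-z_j)^{-(\lambda_i,\lambda_j)}
   \prod_{b,i}(t_b-z_i)^{(\lambda_i,\beta_b)}
   \prod_{b<b'}(t_b-t_{b'})^{-(\beta_b,\beta_{b'})},
 \qquad\eta=d_t\log R .
\]
The weight function of \cite{SV} is
\[
 W(t;z)=\sum\ \bigotimes_{i=1}^n
 \frac{y_{b_1}\cdots y_{b_p}}
 {(t_{b_1}-t_{b_2})\cdots(t_{b_{p-1}}-t_{b_p})(t_{b_p}-z_i)} ,
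\]
where the sum is over all ways of distributing $1,\dots,D$ among $n$
ordered lists $(b_1,\dots,b_p)$. For $\phi\in E$ define a logarithmic form
$\omega_\phi$ by
\[
 \omega_\phi\,v_\nu=\phi\bigl(W(t;z)\,v_{\lambda_1}\otimes\dots\otimes
 v_{\lambda_n}\bigr)\,dt_1\wedge\dots\wedge dt_D .
\]

Let $P$ be the fibre of $\overline M_{0,n+1+D}\to\overline M_{0,n+1}$ over
$(z,\infty)$. It compactifies the complement of the hyperplanes $t_b=z_i$,
$t_b=t_{b'}$ by a normal crossings divisor $B=\sum B_j$. Let $a_j$ be the
residue of $\eta$ along $B_j$, and let $B^0$ be the sum of the $B_j$ with
$a_j=0$. Call $B_j$ \emph{resonant} at $\hbar$ if $\hbar a_j\in\Z$.

For a $\Sigma$-invariant divisor $M=\sum m_jB_j$, the complex
\[
 \mc K(M)_\hbar=\bigl(\Omega^\bullet_P(\log B)(M),\ d+\hbar\eta\bigr)
\]
has residues $\hbar a_j-m_j$. We use two standard facts about it
\cite{De}, \cite[Sections 2--3]{EV}. First, it computes the cohomology of
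$\mc L_\hbar=\ker(d+\hbar\eta)$, extended by zero across the resonant $B_j$
with $\hbar a_j>m_j$ and by derived direct image across the other
components. (The two extensions agree across a non-resonant component.)
Second, if $\hbar$ is rational and all residues lie in $[0,1]$, then the
filtration by degree of forms degenerates at $E_1$ and induces the Hodge
filtration.

We also need the following known results.
\begin{enumerate}
\item[(A)] For every $\hbar\in\C^\times$, the map
$\phi\mapsto[\omega_\phi]$ identifies $E$ with the image of
\[
 \mathbb H^D(P,\mc K(-B^0)_\hbar)^\chi\to\mathbb H^D(P,\mc K(0)_\hbar)^\chi ,
\]
and takes the KZ connection with $\kappa=1/\hbar$ to the Gauss--Manin
connection. For rational $\kappa$ this image is $KZ_\kappa(\vl,\nu^*)$. See
\cite{L,BBM,BFM} or \cite[Section 7.3]{BF2}.
\item[(B)] If $\phi\in CB_j$, $j\ge1$, then $R^\hbar\omega_\phi$ is square
integrable for $\hbar=1/(j+h^\vee)$. See \cite{R,B}, and
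\cite[Section 4.1]{BF1} for $\nu\ne0$.
\end{enumerate}
The real $\hbar$ for which $R^\hbar\omega_\phi$ is square integrable form
an open interval, and $CB_j=E$ for $j\gg0$. So (B) holds for all
$0<\hbar\le1/(j+h^\vee)$. It also follows that
\begin{equation}\label{e:nopole}
 \text{no $\omega_\phi$ has a pole along a component $B_j$ with $a_j\le0$.}
\end{equation}

\subsection{A vector bundle on the line of levels}

Write $\hbar=u_1/u_0$. The complexes $\mc K(M)_\hbar$ are the finite fibres
of a complex $\mc K(M)$ on $P\times\PP^1$, with terms
$\Omega^p_P(\log B)(M)\boxtimes\mc O(p-D)$ and differential
$u_0d+u_1\eta$. Let $\mc H(M)$ be the $\chi$-part of its $D$-th direct
image on $\PP^1$.

On $\mc K(M)/\mc K(M-B_j)$, the residue map is a homotopy between $0$ and
multiplication by $u_1a_j-u_0m_j$. Hence, if $M$ and $M'$ agree along
$B^0$, the sheaves $\mc H(M)$ and $\mc H(M')$ are canonically isomorphic
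near $\hbar=\infty$, and near any finite point where $M$ and $M'$ prescribe
the same extension of $\mc L_\hbar$.

For an irrational number $\delta>0$ put
\[
 M_\delta=\sum\lfloor\delta a_j\rfloor B_j,\qquad
 \mc E_\delta=\operatorname{im}\bigl(\iota:\mc H(M_\delta-B^0)\to
 \mc H(M_\delta)\bigr).
\]
Across a resonant component with $a_j\ne0$, the divisor $M_\delta$
prescribes extension by zero exactly when $(\hbar-\delta)a_j>0$. For $M=0$
the condition is $\hbar a_j>0$.

\begin{lemma}\label{l:bundle}
Let $\kappa>0$ be rational with $\delta<1/\kappa$, and suppose that no
$B_j$ with $a_j\ne0$ is resonant at a point of $[\delta,1/\kappa)$. Then
$\mc E_\delta$ is a vector bundle of degree at most $0$, whose formation
commutes with passage to fibres. Its fibre at $1/\kappa$ is
$KZ_\kappa(\vl,\nu^*)_z$, and $\F^{D-k}_\kappa$ is the image of
$H^0(\PP^1,\mc E_\delta(k))$ in this fibre.
\end{lemma}

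\begin{proof}
For $\hbar\ne0$, the hypercohomology of $\mc K(0)_\hbar$ is the cohomology
of the global logarithmic forms with differential $\hbar\eta$, so its
dimension does not depend on $\hbar$. The same holds for
$\mc K(-B^0)_\hbar$, which is Verdier dual to $\mc K(0)_{-\hbar}$. Choose
a large integer $N$ for which $R^N$ is a $\Sigma$-invariant rational
function. The sheaves given by $M_\delta$ and $M_\delta-B^0$ at a point
$\hbar\in\C$ are isomorphic to those given by $0$ and $-B^0$ at one of the
points $\hbar\pm N$. Hence their cohomology has constant dimension on $\C$,
and by (A) the map between them has rank $\dim E$ in degree $D$. (We take
$\chi$-parts throughout.)

Let $M$ be $M_\delta$ or $M_\delta-B^0$. At $\hbar=1/\kappa$ all residues
lie in $[0,1]$, so the Hodge spectral sequence degenerates there. By the
constancy of dimensions, the spectral sequence of sheaves
\[
 E_1^{p,q}=H^q(P,\Omega^p_P(\log B)(M))^\chi\otimes\mc O(p-D)
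\]
degenerates at the generic point of $\PP^1$. Its terms are locally free, so
it degenerates everywhere. Thus $\mc H(M)$ is a filtered vector bundle,
compatible with base change, with graded pieces $E_1^{p,D-p}$.

The map $\iota$ is filtered and $\gr\iota$ is constant. At $1/\kappa$ it is
a morphism of mixed Hodge structures, hence strict, so $\gr\iota$ has rank
$\dim E$. At any point of $\PP^1$ the rank of $\iota$ lies between that of
$\gr\iota$ and the generic rank $\dim E$. So $\iota$ has constant rank and
is strict at every point. Therefore $\mc E_\delta$ is a subbundle of
$\mc H(M_\delta)$, filtered by subbundles $\F^p\mc E_\delta$ which induce
the Hodge filtration at $1/\kappa$, and $\gr^p\mc E_\delta$ is a sum of
copies of $\mc O(p-D)$. After twisting by $\mc O(k)$, the subbundle
$\F^{D-k}\mc E_\delta$ is globally generated and the quotient by it has no
sections.
\end{proof}

\begin{lemma}\label{l:trivial}
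Outside the real interval $0<\hbar<\delta$, the map
$\phi\mapsto[\omega_\phi]$ identifies $\mc E_\delta$ with $E\otimes\mc O$.
\end{lemma}

\begin{proof}
Outside $[0,\delta)$ we may replace $M_\delta$ by $0$. Away from $\hbar=0$,
the sheaf $\mc H(0)$ is the constant bundle of global logarithmic $D$-forms
modulo multiples of $\eta$. So the claim there follows from (A), and
extends to $\infty$ because both sides are subbundles. The stalk of
$\mc E_\delta$ at $0$ does not depend on $\delta$, so we may take $\delta$
small. By \eqref{e:nopole}, each $\omega_\phi$ is then a section of
$\Omega^D_P(\log B)(M_\delta-B^0)$. This gives a generically bijective map
$E\otimes\mc O\to\mc E_\delta$ on $\PP^1$, which is bijective since
$\deg\mc E_\delta\le0$.
\end{proof}

\subsection{The Hermitian form}

Let $\hbar_0$ correspond to $s=\ell_0$. The analytic stalk of
$\mc E_\delta$ at $\hbar_0$ is $\Lambda=E\otimes A$ if $\delta<\hbar_0$.
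If $\delta>\hbar_0$ it is another lattice $\Lambda^-\subset E\otimes K$,
independent of $\delta$.

The complex conjugate of $\mc L_{\bar\hbar}$ is dual to $\mc L_\hbar$.
Moving $\delta$ across $\hbar_0$ interchanges the two kinds of extension
across the resonant components with $a_j\ne0$, and subtracting $B^0$
interchanges them across $B^0$. So Poincar\'e duality identifies $\iota$
for $\delta>\hbar_0$ with the conjugate transpose of $\iota$ for
$\delta<\hbar_0$. It therefore gives a perfect sesquilinear pairing of the
images,
\begin{equation}\label{e:perfect}
 H:\Lambda^-\times\Lambda\to A .
\end{equation}
Globally, $H$ is a sesquilinear form on $E$ which is meromorphic in
$\hbar\in\C^\times$, is regular and nondegenerate at irrational $\hbar$,
and is flat for the KZ connection. When the forms are square integrable it
is given, after normalising by a constant, by
\begin{equation}\label{e:integral}
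 H(\phi,\psi)=\frac{i^{D^2}}{|\Sigma|}\int_{\C^D}
 |R|^{2\hbar}\,\omega_\phi\wedge\overline{\omega_\psi}.
\end{equation}
Indeed, for rational $\hbar$ this is the cup product of two holomorphic
forms on a smooth compactification of the cyclic cover, and the general
case follows by continuity.

\begin{proposition}\label{p:poly}
Let $\kappa=\ell+h^\vee$. Then $\F^{D-k}_\kappa$ consists of the values
$\phi(\ell)$ of the polynomials $\phi\in E[s]$ of degree at most $k$ which
lie in $\Lambda^-$ at every rational $\ell_0>\ell$.
\end{proposition}

\begin{proof}
Choose $\delta$ as in Lemma \ref{l:bundle}, and write
$\mc O(k)=\mc O(k\cdot\{s=\infty\})$. We have $\Lambda^-=\Lambda$ for
$\hbar_0\in[\delta,1/\kappa)$. So by Lemma \ref{l:trivial} these
polynomials are exactly the global sections of $\mc E_\delta(k)$.
\end{proof}

\section{The Hermitian form and Drinfeld's category}\label{s:form}

The goal of this section is Proposition \ref{p:dual}, which describes
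$\Lambda^-$ using only solutions of the KZ equations.

\subsection{Recall of Drinfeld's category}

Let $\Sol(\vl,\nu)$ be the space of solutions of \eqref{e:KZ}, with
$\kappa=1/\hbar$, on the real chamber $z_1<\dots<z_n$. We omit $\nu$ when
it is $0$.

For irrational $\hbar$ solutions can be composed. Let
$\phi''\in\Sol((\lambda_i,\dots,\lambda_j),\mu)$, and let $\phi'$ be a
solution for the tuple in which $\lambda_i,\dots,\lambda_j$ are replaced by
$\mu$, placed at a point $x$. Put $z_p=x+\epsilon u_p$ for $i\le p\le j$,
and let $z'$ be the configuration in which these points are replaced by
$x$. The composite $\phi'\circ(1\otimes\phi''\otimes1)$ is the solution
\begin{equation}\label{e:comp}
 \epsilon^{\hbar e}\sum_{d\ge0}\epsilon^dY_d,\qquad
 Y_0=\phi'(z')\circ(1\otimes\phi''(u)\otimes1),\qquad
 2e=c(\mu)-\sum_{p=i}^jc(\lambda_p).
\end{equation}
We often abbreviate it to $\phi'\circ\phi''$. In this way $\Sol(\vl,\nu)$
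becomes the space of morphisms $V(\vl)\to V_\nu$ in a semisimple monoidal
category, Drinfeld's category. We use two theorems about it, both valid for
irrational $\hbar$.
\begin{enumerate}
\item[(C)] It is monoidally equivalent, preserving highest weights, to the
category of finite-dimensional modules of type $1$ over the quantum group
\cite{KL,NT1}. In particular it is rigid, and the product of the left and
right dimensions of $V_\lambda$ is the square of
\[
 \dim_qV_\lambda=\prod_{\alpha>0}
 \frac{\sin\pi\hbar(\lambda+\rho,\alpha)}{\sin\pi\hbar(\rho,\alpha)} .
\]
\item[(D)] Every monoidal structure on its identity functor acts on
$\Sol((\lambda,\mu),\nu)$ by a scalar
$g(\lambda)g(\mu)g(\nu)^{-1}\sigma(\lambda,\mu)$. Here $g$ is a
$\C^\times$-valued function, and $\sigma$ is a $2$-cocycle of modulus one
on the weight lattice modulo the root lattice \cite{NT2}.
\end{enumerate}

The $Y_d$ in \eqref{e:comp} are determined by a recursion which, near a
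given value of $\hbar$, is singular for only finitely many $d$. So
composition is meromorphic in $\hbar$, and we may also regard the spaces
$\Sol$ as vector spaces over $K$. Let $\Lambda(\vl,\nu)$ be the lattice of
solutions which are holomorphic at $s=\ell_0$; this can be tested at any
one $z$. Since $H$ is flat, $\Lambda^-$ defines the $H$-dual lattice
$\Lambda^-(\vl,\nu)$. The solution \eqref{e:comp} lies in $\Lambda$ if and
only if all the $Y_d$ are holomorphic at $\ell_0$.

\subsection{Factorisation of the Hermitian form}

\begin{lemma}\label{l:mult}
Let $\phi'\circ\phi''$ and $\psi'\circ\psi''$ be composites formed at the
same cluster of points. If they pass through the same $V_\mu$, then
\[
 H(\phi'\circ\phi'',\psi'\circ\psi'')=H(\phi',\psi')\,H(\phi'',\psi'').
\]
If they pass through different $V_\mu$, they are orthogonal.
\end{lemma}

\begin{proof}
Both sides are meromorphic, so we may take $\hbar>0$ small and irrational.
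Since $H$ is flat, we may compute it from \eqref{e:integral} by letting
$\epsilon\to0$. To simplify notation let $x=0$, and let the cluster be
$z_1,\dots,z_j$ with $2\le j<n$.

The varieties $P$ form a smooth total space over the $\epsilon$-disc,
pulled back from $\overline M_{0,n+1+D}$. The special fibre is reduced, and
together with the horizontal boundary it has normal crossings. Its
components $P_I$ are indexed by the subsets $I\subset\{1,\dots,D\}$ of
variables $t_b=\epsilon\tau_b$ lying in the cluster. Two of them meet only
if the subsets are nested. Put
$\mu_I=\sum_{p\le j}\lambda_p-\sum_{b\in I}\beta_b$. Since
$(\beta_b,\beta_b)=2(\rho,\beta_b)$, the order of $\epsilon^eR$ along $P_I$
is $(c(\mu)-c(\mu_I))/2$.

Let $Y_0$ be the leading coefficient of $\phi'\circ\phi''$. Then
$\omega_{Y_0}$ is a relative logarithmic form. The terms of $W$ which
survive on $P_I$ are those in which the elements of $I$ come last in the
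lists at $z_1,\dots,z_j$. Summing over them, the restriction of
$\omega_{Y_0}$ to $P_I$ has coefficient
\[
 \phi'\Bigl(W(t_{I^c};z')\bigl(
 \phi''(W(\tau_I;u)\,v_{\lambda_1}\otimes\dots\otimes v_{\lambda_j})
 \otimes v_{\lambda_{j+1}}\otimes\dots\otimes v_{\lambda_n}\bigr)\Bigr).
\]
This vanishes unless $\mu_I$ is a weight of $V_\mu$. For such a weight
$c(\mu_I)<c(\mu)$, unless $\mu_I=\mu$. Call $P_I$ \emph{essential} in the
last case. The restriction is then $\omega_{\phi'}\boxtimes\omega_{\phi''}$,
and $\epsilon^eR$ restricts to the product of the two functions $R$.

By this and \eqref{e:nopole}, for small $\hbar>0$ the logarithmic form
$(\epsilon^eR)^\hbar\omega_{Y_0}$ has positive order along every boundary
component other than the essential ones. Along these its order is
nonnegative, and they are pairwise disjoint. Near a point of the special
fibre choose coordinates with $\epsilon=x_1\cdots x_p$, such that only
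$x_1=0$ can be essential. In the coordinates $x_2,x_3,\dots$ on the fibres,
the integrand of \eqref{e:integral} is bounded by an integrable function
independent of $\epsilon$. By dominated convergence, the limit of the
integral is the sum of the integrals over the components which are
essential for both forms. There are none if the two weights $\mu$ differ.
Otherwise there are $|\Sigma|/(|\Sigma'||\Sigma''|)$ of them, where
$\Sigma'$ and $\Sigma''$ are the groups for the two factors, and this gives
the stated product.

Finally, the same estimate shows that any fixed vector of $E$ has norm
$O(\epsilon^{-C\hbar})$, with $C$ independent of $\hbar$. So the terms of
\eqref{e:comp} with $d\ge1$ do not contribute to the limit.
\end{proof}

\subsection{Identification of the lattice $\Lambda^-$}

Choose $\g$-maps $e_\lambda:V_\lambda\otimes V_{\lambda^*}\to\C$ and
$i_\lambda:\C\to V_{\lambda^*}\otimes V_\lambda$ forming a duality of
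vector spaces, with the obvious choice for $\lambda=0$. In Drinfeld's
category $(e_\lambda\otimes1)\circ(1\otimes i_\lambda)$ is a scalar
$\zeta_\lambda$. The diagram automorphism $\lambda\mapsto\lambda^*$ shows
that $\zeta_{\lambda^*}=\zeta_\lambda$. The product of the left and right
dimensions is $(\dim V_\lambda)^2/\zeta_\lambda\zeta_{\lambda^*}$, so (C)
gives $\zeta_\lambda=\pm\dim V_\lambda/\dim_qV_\lambda$.

If $\lambda$ is of level $\ell_0$, then
$0<\hbar_0(\lambda+\rho,\alpha)<1$ for all $\alpha>0$. Also, $e_\lambda$ is
a conformal block of level $(\lambda,\theta)$, so by (B) the integral
\eqref{e:integral} for $H(e_\lambda,e_\lambda)$ converges near $\hbar_0$
and is positive. Hence
\begin{equation}\label{e:units}
 \zeta_\lambda\in A^\times,\qquad H(e_\lambda,e_\lambda)\in A^\times .
\end{equation}

Put $\vl^\dagger=(\lambda_n^*,\dots,\lambda_1^*)$. Nesting the maps above
gives morphisms
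\[
 e_{\vl}:V(\vl)\otimes V(\vl^\dagger)\to V_0,\qquad
 i_{\vl}:V_0\to V(\vl^\dagger)\otimes V(\vl).
\]
For $\psi\in\Sol(\vl^\dagger)$ and $\phi\in\Sol(\vl)$ set
$\langle\psi,\phi\rangle=(\psi\otimes\phi)\circ i_{\vl}$.

\begin{proposition}\label{p:dual}
If all the $\lambda_i$ are of level $\ell_0$, then
\[
 \Lambda^-(\vl)=\{\phi\in\Sol(\vl):\ \langle\psi,\phi\rangle\in A
 \text{ for all }\psi\in\Lambda(\vl^\dagger)\}.
\]
\end{proposition}

\begin{proof}
We first allow arbitrary weights. Choose antilinear isomorphisms
$V_{\lambda^*}\cong V_\lambda$ commuting with the compact form of $\g$,
using complex conjugation for $\lambda=0$. Combined with
$(z_1,\dots,z_n)\mapsto(-z_n,\dots,-z_1)$, they give antilinear bijections
\[
 \Sol(\vl,\nu)\to\Sol(\vl^\dagger,\nu^*),\qquad\psi\mapsto\psi^\dagger .
\]
These preserve composition and the lattices $\Lambda$. Let
$(\psi^\dagger)^\vee:V_\nu\to V(\vl)$ be the transpose of $\psi^\dagger$
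for the dualities $(e_\lambda,\zeta_\lambda^{-1}i_\lambda)$, and let
$H'(\phi,\psi)$ be the scalar $\phi\circ(\psi^\dagger)^\vee$. This is a
nondegenerate sesquilinear form. Since transposition reverses composition,
$H'$ satisfies the conclusion of Lemma \ref{l:mult}. For $\nu=0$ we have
$H'(\phi,\psi)=\langle\psi^\dagger,\phi\rangle/\prod\zeta_{\lambda_i}$.

Write $H(\phi,\psi)=H'(T\phi,\psi)$. For real irrational $\hbar$ the
operators $T$ are invertible, and
$T(\phi'\circ\phi'')=T\phi'\circ T\phi''$. Applied to the two bracketings
of a triple product, this says that the operators $T$ for $n=2$ form a
monoidal structure on the identity functor. We apply (D), noting that
$|g(0)|=1$ since $T=1$ when all weights are $0$. Thus $T$ acts on
$\Sol(\vl)$ by a scalar $\gamma(\vl)$, which is meromorphic in $\hbar$ and
has modulus $\prod|g(\lambda_i)|$ at real irrational $\hbar$. Consequently
\[
 |\gamma(\vl)\,\gamma(\lambda_1^*,\dots,\lambda_n^*)|
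 =\prod_i|\gamma(\lambda_i,\lambda_i^*)|
\]
at these points. The diagram automorphism preserves $H$, and preserves $H'$
up to a constant. So the two factors on the left have the same order at
$\hbar_0$.

Now $H'(e_\lambda,e_\lambda)$ is a nonzero constant times
$\zeta_\lambda^{-1}$. For weights of level $\ell_0$, the factors on the
right are therefore units by \eqref{e:units}. Hence
$\gamma(\vl)\in A^\times$, and the proposition follows from
\eqref{e:perfect}.
\end{proof}

\section{The theta divisor and the vacuum module}\label{s:theta}

In this section we prove Theorem \ref{t:all}. The $\lambda_i$ and $\nu$
are of level $\ell$, and $\ell_0>\ell$ is rational.

\subsection{The $V$-filtration}

Define $\mc J\subset\mc O(*\Theta)\otimes A$ by
$\mc Jf^s=(\DD\otimes A)f^s$. This does not depend on $f$ and commutes
with smooth pullback, so it is a sheaf on $\Bun$. Put
\[
 \Lambda_\Theta=H^0(\Bun,\mc V\otimes\mc J)\subset E\otimes A .
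\]

On a chart, let $\KM^\bullet$ be the Kashiwara--Malgrange filtration of
$\mc N=\mc O(*\Theta)[s]f^s$; we follow \cite{MP}. The operator $s+\gamma$
is nilpotent on $\gr^\gamma_\KM$, and the automorphism
$g(s)f^s\mapsto g(s+1)f^{s+1}$ maps $\KM^\gamma$ onto $\KM^{\gamma+1}$.
Moreover
\begin{equation}\label{e:sandwich}
 \KM^{j'}\subset\DD[s]f^{s+j}\subset\KM^j
 \qquad(j\in\Z,\ j'\gg j).
\end{equation}

\begin{lemma}\label{l:V}
$ $
\begin{enumerate}
\item $\mc Jf^s=(\DD\otimes A)f^{s+j}$ for every integer $j>-\ell_0$.
\item A polynomial $g$ of degree at most $k$ lies in $\mc G_k$ if and only
if $gf^s\in\KM^{-\ell}$, if and only if $g\in\mc J$ for every rational
$\ell_0>\ell$.
\item With $\mc G_{-1}=0$, there are exact sequences
\[
 0\to\mc G_{k-1}\xrightarrow{\ s-\ell\ }\mc G_k
 \xrightarrow{\ s=\ell\ }\mc F_k\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $\KM^\gamma$ with $\gamma>-\ell_0$ all agree after localising at
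$s=\ell_0$. With \eqref{e:sandwich} this gives (1). As $\C[s]$-modules,
$\KM^{-\ell}/\DD[s]f^s$ is supported at rational points $s\le\ell$, and
$\mc N/\KM^{-\ell}$ at rational points $s>\ell$. This gives (2), and shows
that the kernel of evaluation in (3) is $(s-\ell)\mc G_{k-1}$.

By \cite[Theorem A$'$]{MP}, for rational $\gamma>0$ the sheaf
$f^{-k}I_k(\gamma\Theta)$ consists of the values $g(-\gamma)$, where
$\deg g\le k$ and $gf^s\in\KM^\gamma$. Take $\gamma=m-\ell$ and replace $s$
by $s-m$. This shows that the image of evaluation in (3) is the sheaf
\eqref{e:F}.
\end{proof}

\subsection{Localisation}

Let $X$ be the scheme of $G$-bundles on $\PP^1$ with a trivialisation on
the formal disc at $0$. The preimage of the trivial bundle is $G[[t]]/G$.
Its ring of functions $\VV^\vee=\bigoplus\VV^\vee_d$ is graded by loop
rotation, with finite-dimensional pieces. The affine Lie algebra acts at
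level one on $\mc O_X(\Theta)$. It therefore acts at level $s$ on
$\VV^\vee[s]$, by operators which become regular differential operators
under $g\mapsto gf^s$. The subalgebra $\g[t]$ acts by left translation.

Let $\VV=U(t^{-1}\g[t^{-1}])=\bigoplus\VV_d$, so that $\VV[s]$ is the
vacuum module of level $s$. Acting on the function $1$ defines the
Shapovalov map
\[
 \sh:\VV\otimes A\to\VV^\vee\otimes A .
\]
It is an isomorphism over $K$, since the vacuum module is irreducible at
generic level.

Let $\nu=0$ and $\phi\in E\otimes A$. Define
$\phi_d:V(\vl)\to\VV^\vee_d\otimes A$ by
\[
 \sum_d\epsilon^d\phi_d(v_1\otimes\dots\otimes v_n)(g)
 =\phi\bigl(g(\epsilon z_1)^{-1}v_1\otimes\dots\otimes
 g(\epsilon z_n)^{-1}v_n\bigr),\qquad g\in G[[t]].
\]
The formal sum $\sum\phi_d$ is $\g[t]$-linear, with $t$ acting on the
$i$-th factor by $z_i$.

\begin{lemma}\label{l:loc}
We have $\phi\in\Lambda_\Theta$ if and only if each $\phi_d$ takes values
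in $\sh(\VV_d\otimes A)$.
\end{lemma}

\begin{proof}
Regard $\phi$ as a section over $\Bun\times\mathbb A^1_\epsilon$, with the
marked points at $\epsilon z_i$. On an affine chart, its class modulo
$\mc J$ is a vector of polynomials in $\epsilon$ with coefficients in
$(\mc O(*\Theta)\otimes A)/\mc J$. Scaling $\PP^1$ preserves $\Theta$, so
this class vanishes for $\epsilon\ne0$ exactly when
$\phi\in\Lambda_\Theta$. This is therefore also equivalent to the vanishing
of its Taylor series at $\epsilon=0$. On $X$ the evaluation bundles are
trivialised over $\C[[\epsilon]]$, and the Taylor series of $\phi$ is
$\sum\epsilon^d\phi_d$. So it suffices to show that the degree $d$ part
$L_d$ of $H^0(X,\mc J)$ equals its submodule $\sh(\VV_d\otimes A)$.

By Lemma \ref{l:V}(1) and \cite[Section 4.2]{BB}, the twisted $\DD$-module
$\mc J/(s-\ell_0)\mc J$ is the $!$-extension of the structure sheaf of
$G[[t]]/G$. Its pullback to Kashiwara's flag scheme, a $G/B$-bundle over
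$X$, is a quotient of the $!$-extension from the open Schubert cell. Let
$\Lambda_0$ be the basic affine weight. The weight $\ell_0\Lambda_0$,
shifted by the affine $\rho$, is regular dominant and non-critical. For
such a weight, \cite[Theorem 1.2]{KT} says that the functor of weight-finite
global sections is exact on equivariant holonomic twisted $\DD$-modules,
and sends the $!$-extension from the open cell to the Verma module. Hence
the weight-finite sections of $\mc J/(s-\ell_0)\mc J$ are generated by $1$.
This means that
\[
 L_d=\sh(\VV_d\otimes A)+(s-\ell_0)L_d .
\]
Since $L_d\subset\VV_d^\vee\otimes A$ is finitely generated, Nakayama's
lemma finishes the proof.
\end{proof}

\subsection{Sewing and contraction}

\begin{lemma}\label{l:sew}
Let $\phi\in\Lambda(\vl)$, continued along any path to $z\in\mc C_n$. Then
$\phi(z)\in\Lambda_\Theta$ if and only if
$\psi\circ(1\otimes\phi\otimes1)\in\Lambda$ for every tuple $\vec\mu$ of
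dominant weights, every $\psi\in\Lambda(\vec\mu)$, and every position of
insertion. In particular, this condition does not depend on $z$.
\end{lemma}

\begin{proof}
Let $\psi$ be evaluated at real points $w_j\ne0$, and insert the cluster
$\epsilon z$ at $0$. Extend $\psi(w)$ to the unique
$\g[t^{-1}]$-invariant functional $\tilde\psi$ on $\VV\otimes V(\vec\mu)$.
Put
\[
 Y(v\otimes v')=\sum_d\epsilon^d\,
 \tilde\psi\bigl(\sh^{-1}\phi_d(v)\otimes v'\bigr).
\]
For an orthonormal basis $J^a$ of $\g$, the degree operator on $\VV$ is
\[
 \frac\hbar2\sum_a\Bigl(J^a_0J^a_0+2\sum_{p>0}J^a_{-p}J^a_p\Bigr).
\]
Moving $J^a_p$ to $v$ and $J^a_{-p}$ to $v'$ gives
\[
 \epsilon\frac{dY}{d\epsilon}=\hbar\,Y\circ\Bigl(\frac C2+
 \sum_{i,j}\frac{\epsilon z_i}{\epsilon z_i-w_j}\Omega_{ij}\Bigr),
\]
where $C$ is the Casimir operator of $V(\vl)$. This is the KZ equation
along the $\epsilon$-line for $\epsilon^{-\hbar\sum c(\lambda_i)/2}Y$. So
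the coefficients of $Y$ are the $Y_d$ of \eqref{e:comp} for
$\psi\circ(1\otimes\phi\otimes1)$. By Lemma \ref{l:loc} they are
holomorphic at $\ell_0$ if $\phi(z)\in\Lambda_\Theta$.

For the converse it suffices to show that the functionals
$\tilde\psi(\,\cdot\otimes v')$, with $\psi(w)$ independent of $s$, span
the dual of $\VV_d$. Suppose that they all kill $u$. They are polynomial in
the $1/w_j$, so they still kill $u$ when one point is sent to $\infty$.
Placing at $\infty$ the dual of the tensor product of the other
representations, we see that the antipode of $u$ kills every tensor product
of evaluation modules. The common annihilator of these modules is a Hopf
ideal of $U(t^{-1}\g[t^{-1}])$ with no nonzero primitive element. It is
therefore zero, and $u=0$.
\end{proof}

\begin{lemma}\label{l:contract}
Let $\Xi\in\Lambda$ be a solution whose weights include a consecutive
cluster $\vec\mu$. Let $\xi:V_0\to V(\vec\mu)$ be a morphism over $K$ such
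that $\psi\circ\xi\in A$ for all $\psi\in\Lambda(\vec\mu)$. Then
$\Xi\circ(1\otimes\xi\otimes1)\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\psi_j$ be an $A$-basis of $\Lambda(\vec\mu)$. Write the component of
$\Xi$ in which the cluster passes through $V_0$ as
$\sum_j\Xi_j\circ(1\otimes\psi_j\otimes1)$. It suffices to show that
$\Xi_j\in\Lambda$.

Scale the cluster by $\epsilon$. Then
$Y=\epsilon^{\hbar\sum c(\mu_p)/2}\,\Xi$ satisfies
$\epsilon\,dY/d\epsilon=Y\circ(\hbar C/2+O(\epsilon))$, where the Casimir
operator $C$ of the cluster is semisimple with nonnegative eigenvalues. As
$\operatorname{Re}\hbar>0$, Gronwall's inequality shows that $Y$ is bounded
and has a limit as $\epsilon\to0^+$, uniformly for $s$ near $\ell_0$. The
limit is therefore holomorphic in $s$. Since $c(\mu)>0$ for dominant
$\mu\ne0$, it equals $\sum_j\Xi_j(z')\circ(1\otimes\psi_j(u)\otimes1)$ for
$s\ne\ell_0$, by \eqref{e:comp}.
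\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:all}}

\begin{proposition}\label{p:equal}
For every $z\in\mc C_n$ we have $\Lambda_\Theta=\Lambda^-$.
\end{proposition}

\begin{proof}
First let $\nu=0$. By Lemma \ref{l:sew} we may regard $\Lambda_\Theta$ as a
submodule of $\Lambda(\vl)$.

Let $\phi\in\Lambda_\Theta$ and $\psi\in\Lambda(\vl^\dagger)$. Then
$\psi\otimes\phi\in\Lambda$ by Lemma \ref{l:sew}. Applying Lemma
\ref{l:contract} with $\xi=i_{\lambda_1},\dots,i_{\lambda_n}$ in turn gives
$\langle\psi,\phi\rangle\in A$. So $\phi\in\Lambda^-$ by Proposition
\ref{p:dual}.

Conversely, let $\phi\in\Lambda^-$ and put
$\xi=(1\otimes\phi)\circ i_{\vl}:V_0\to V(\vl^\dagger)$. By Proposition
\ref{p:dual}, $\xi$ satisfies the hypothesis of Lemma \ref{l:contract}.
Each $e_{\lambda_i}$ has a pole of order at most $(\lambda_i,\theta)<\ell_0$
along $\Theta$, so it lies in the corresponding $\Lambda_\Theta$ by Lemma
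\ref{l:V}(1). Let $\psi\in\Lambda(\vec\mu)$, where $\vec\mu$ may be empty.
Inserting $e_{\lambda_1},\dots,e_{\lambda_n}$ one at a time, Lemma
\ref{l:sew} gives $\psi\circ(1\otimes e_{\vl}\otimes1)\in\Lambda$. Now
contract with $\xi$. Since
\[
 e_{\vl}\circ(1\otimes\xi)=\Bigl(\prod_i\zeta_{\lambda_i}\Bigr)\phi,
\]
Lemma \ref{l:contract} and \eqref{e:units} show that
$\psi\circ(1\otimes\phi\otimes1)\in\Lambda$. For empty $\vec\mu$ this says
that $\phi\in\Lambda$, and then Lemma \ref{l:sew} gives
$\phi\in\Lambda_\Theta$.

For general $\nu$ consider the bijection
$\phi\mapsto\hat\phi=e_\nu\circ(\phi\otimes1)$ from $\Sol(\vl,\nu)$ to
$\Sol((\vl,\nu^*),0)$. By the M\"obius covariance of the KZ equations,
\[
 \hat\phi(z,w)=\prod_i(w-z_i)^{-\hbar c(\lambda_i)}\cdot
 e_\nu\circ\Bigl(\phi\Bigl(\frac1{w-z_1},\dots,\frac1{w-z_n}\Bigr)
 \otimes1\Bigr).
\]
So it preserves $\Lambda$. It also preserves $\Lambda_\Theta$, which
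depends only on the pointed curve. By Lemma \ref{l:mult} and
\eqref{e:units} it multiplies $H$ by a unit, so it preserves $\Lambda^-$.
This reduces the claim to the case $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
By Lemma \ref{l:V}(2), $H^0(\Bun,\mc V\otimes\mc G_k)$ consists of the
polynomials in $E[s]$ of degree at most $k$ which lie in $\Lambda_\Theta$
at every rational $\ell_0>\ell$. Now apply Propositions \ref{p:equal} and
\ref{p:poly}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:prod}]
Let $\phi(s)$ be a section of $\mc V\otimes\mc G_k$. Locally, the
components of $\phi(s-j)f^{s-j}$ lie in $\KM^{-\ell-j}$, and $f^j\sigma$ is
regular. So the Cartan product of $\phi(s-j)$ and $\sigma$ has components
in the sheaf $\mc G_k$ for the level $\ell+j$. Set $s=\ell+j$ and apply
Theorem \ref{t:all}.
\end{proof}

\section{The case of $\slg_r$}\label{s:van}

In this section $G=SL_r$. We prove the vanishing statement of Theorem
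\ref{t:A}, from which the rest of the theorem follows.

\subsection{Two results on weights}

We will use the following.
\begin{enumerate}
\item[(E)] (\cite{T2}, \cite[Theorem 3.29]{HL}.) Let a reductive group
$\Gamma$ act on a smooth quasi-projective variety $Y'$, and let $\tau$ be a
cocharacter with parabolic subgroup $\Gamma_\tau$. Let $Z$ be an open
subset of the fixed locus of $\tau$, stable under the centraliser, and let
$Z^+$ be its attracting set. Suppose that
$\Gamma\times_{\Gamma_\tau}Z^+\to Y'$ is a closed embedding, with image
$S$. Let $\mc C$ be a bounded complex of equivariant coherent sheaves. If
the $\tau$-weights of its derived restriction to $Z$ are all smaller than
the weight of the determinant of the conormal bundle of $S$, then
$\mathbb H^\bullet(Y',\mc C)^\Gamma=
\mathbb H^\bullet(Y'\setminus S,\mc C)^\Gamma$.
\item[(F)] (\cite[Theorem 1.1]{CD}.) Let $(\mc M,F)$ be a filtered direct
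summand of the left $\DD$-module of a mixed Hodge module on
$Z\times\mathbb A^q$. Suppose that $\mc M$ and $F$ are graded by the
eigenvalues of the Euler field $\sum x_i\partial_{x_i}$ of $\mathbb A^q$.
Grade the Koszul complex of $x_1,\dots,x_q$ on $F_k\mc M$ by the degree in
its last term. Then it is exact in all positive degrees. That is, the
derived restriction of $F_k\mc M$ to $Z\times\{0\}$ lives in Euler degrees
at most $0$.
\end{enumerate}

\subsection{Matrix pencils}

The representations $V_{\lambda_1}^*,\dots,V_{\lambda_n}^*,V_\nu$ are Schur
functors $\mathbb S_{\pi_i}(\C^r)$, $1\le i\le n+1$, where each partition
$\pi_i$ has at most $r-1$ rows and at most $\ell$ columns. Put
$z_{n+1}=\infty$. We may assume that $p=\sum|\pi_i|/r$ is an integer, since
otherwise the centre of $G$ kills all cohomology. Fix
\begin{equation}\label{e:N}
 N\ge(n+1)(r-1)+p .
\end{equation}
Let $\Bun_N\subset\Bun$ be the open substack of bundles all of whose line
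bundle summands have degree at least $-N$.

Let $W_1$ and $W_0$ be vector spaces of dimensions $rN$ and $r(N+1)$. The
group $\Gamma=GL(W_1)\times GL(W_0)$ acts on the affine space
$Y=\Hom(W_1,W_0)^{\oplus2}$ of pencils
\[
 Q=\bigl[W_1\otimes\mc O(-N-1)\to W_0\otimes\mc O(-N)\bigr],
\]
which we regard as complexes on $\PP^1$ in degrees $-1$ and $0$. Let
$Y^\circ$ be the open set of pencils which are injective on every fibre. By
the Beilinson resolution, $[Y^\circ/\Gamma]$ is the analogue of $\Bun_N$
for $GL_r$-bundles of degree $0$, and $\Bun_N$ is a $\mathbb G_m$-torsor
over it. The determinant $f$ of
\[
 W_1\otimes H^1(\mc O(-N-2))\to W_0\otimes H^1(\mc O(-N-1))
\]
is a semi-invariant polynomial on $Y$ which defines $\Theta$ on $Y^\circ$.
So the Hodge filtration of $\mc O_Y[1/f]f^\ell$ extends $\mc F_k$ to an
equivariant coherent subsheaf of $\mc O_Y[1/f]$.

Using Schur complexes, put
\[
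 \mc V^\bullet=(\det W_0\otimes\det W_1^*)^{-p}\otimes
 \bigotimes_{i=1}^{n+1}\mathbb S_{\pi_i}(Q_{z_i}).
\]
This is a complex of equivariant vector bundles on $Y$ in degrees at most
$0$. On $Y^\circ$ it resolves the descent of $\mc V$ on which the scalars
act trivially. Therefore
\begin{equation}\label{e:descent}
 H^i(\Bun_N,\mc V\otimes\mc F_k)=
 \mathbb H^i(Y^\circ,\mc V^\bullet\otimes\mc F_k)^\Gamma .
\end{equation}

\subsection{The strata}

By Kronecker's classification, an indecomposable pencil has dimension
vector $(a,a+1)$, $(a,a)$ or $(a+1,a)$. It then represents, respectively,
$\mc O(a-N)$, a torsion sheaf $\mc O/\mathfrak m_x^a$, or
$\mc O(-N-1-a)[1]$. Write $Q=Q'\oplus Q''$, where $Q''$ collects the
summands of the first kind. Then
\begin{equation}\label{e:hom}
 \Hom(Q',Q'')=0,\qquad\Ext^1(Q'',Q')=0 .
\end{equation}
Let $j$ be the number of summands of the third kind, $d_0$ the length of
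the torsion part, and $d=\deg Q'$. Then
\begin{equation}\label{e:degree}
 d\ge d_0+j(N+1),
\end{equation}
and $Q'$ has dimension vector $(d-jN,\ d-j(N+1))$. Let $S_{j,d}\subset Y$
be the locus with given $j$ and $d$. Thus $Y^\circ=S_{0,0}$, and $d>0$ on
every other stratum.

Fix such a stratum $S=S_{j,d}$ and decompositions $W_i=W_i'\oplus W_i''$ of
the corresponding dimensions. Let $\tau$ act with weight $1$ on the $W_i'$
and weight $0$ on the $W_i''$. Then $Y=Y_{-1}\oplus Y_0\oplus Y_1$, and
$Y_0\oplus Y_1$ consists of the pencils preserving $W'$. Let $Z\subset Y_0$
be the open set where the two blocks are of the types $Q'$ and $Q''$.

A nonzero subpencil of $Q''$ has $\dim W_1<\dim W_0$, and a quotient of
$Q'$ has $\dim W_1\ge\dim W_0$. Hence $Q'$ is the largest of the subpencils
of $Q$ which maximise $\dim W_1-\dim W_0$. Order the pairs $(j,d)$
lexicographically. The image of the proper map
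$\Gamma\times_{\Gamma_\tau}(Y_0\oplus Y_1)\to Y$ then contains $S$, and
lies in the union of $S$ and the larger strata. So the complement $Y'$ of
the larger strata is open. Over $Y'$ this map has source
$\Gamma\times_{\Gamma_\tau}(Z\times Y_1)$ and is injective, and it is
immersive by \eqref{e:hom}. Thus $S\subset Y'$ is as in (E).

The conormal bundle of $S$ has $\tau$-weight $1$ along $Z$. The weight of
its determinant is therefore
\begin{equation}\label{e:codim}
 \dim\Ext^1(Q',Q'')=rd+j(r+j)\ge rd ,
\end{equation}
by Riemann--Roch.

\begin{lemma}\label{l:wF}
The derived restriction of $\mc F_k$ to $Z$ has $\tau$-weights at most
$-\ell d$.
\end{lemma}

\begin{proof}
Since $\Ext^1(Q'',Q')=0$, the slice $Z\times Y_{-1}$ is transverse to the
$\Gamma$-orbits along $Z$. It is then transverse everywhere, because
$\tau^{-1}$ contracts it to $Z$. The Hodge filtration commutes with smooth
pullback, so the derived restriction of $\mc F_k$ to the slice is
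$f^{-\ell}F_k\mc M$, where $\mc M=\mc O_{Z\times Y_{-1}}[1/f]f^\ell$.

The linear functions on $Y_{-1}$ have $\tau$-weight $1$, and $f$ has weight
$(N+1)\dim W_1'-N\dim W_0'=d$. So if $g$ has weight $w$, then $gf^\ell$ has
Euler degree $w+\ell d$. The lemma now follows from (F).
\end{proof}

\begin{lemma}\label{l:wV}
The derived restriction of $\mc V^\bullet$ to $Z$ has $\tau$-weights at
most $(\ell+r-1)d$.
\end{lemma}

\begin{proof}
It suffices to consider the fibre at a point $Q'\oplus Q''$ of $Z$. Let
$d_i$ be the number of torsion summands of $Q'$ supported at $z_i$. The
$z_i$ are distinct, so $\sum_{i\ge1}d_i\le d_0$. The cohomology of
$Q'_{z_i}$ has weight $1$; it has dimension $d_i$ in degree $0$ and
$d_i+j$ in degree $-1$. The cohomology of $Q''_{z_i}$ has weight $0$.

So the weights in the cohomology of $\mathbb S_{\pi_i}(Q_{z_i})$ are sizes
of partitions $\pi'\subset\pi_i$ for which $\mathbb S_{\pi'}(Q'_{z_i})$ is
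not acyclic. Such a $\pi'$ lies in the union of the first $d_i$ rows and
the first $d_i+j$ columns. Hence
$|\pi'|\le d_i\ell+(d_i+j)(r-1)$. The determinant factor has weight $pj$.
Adding these, and using \eqref{e:N} and \eqref{e:degree}, we get the bound
\[
 (\ell+r-1)d_0+j\bigl((n+1)(r-1)+p\bigr)\le(\ell+r-1)d . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:A}}

By Lemmas \ref{l:wF} and \ref{l:wV}, the weights of
$\mc V^\bullet\otimes\mc F_k$ along $Z$ are at most $(r-1)d$. This is
smaller than \eqref{e:codim}. Removing the strata one at a time, (E) and
\eqref{e:descent} give
\[
 H^i(\Bun_N,\mc V\otimes\mc F_k)=
 \mathbb H^i(Y,\mc V^\bullet\otimes\mc F_k)^\Gamma .
\]
The right side vanishes for $i>0$, because $Y$ is affine and the complex
lies in degrees at most $0$. As $N$ grows, the groups in degree $0$ form a
decreasing sequence of subspaces of $E$, which must stabilise. Hence
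$H^i(\Bun,\mc V\otimes\mc F_k)=0$ for all $i>0$ and $k\ge0$.

By Lemma \ref{l:V}(3) and induction on $k$, we obtain
$H^1(\Bun,\mc V\otimes\mc G_{k-1})=0$. So the map in Theorem \ref{t:all} is
onto, and $\F^{D-k}_\kappa=H^0(\Bun,\mc V\otimes\mc F_k)$. \qed

\end{document}
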